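# Upper ranks and the subgroup growth gap for soluble groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Segal's conjecture that a finitely generated soluble group with finite upper $p$-rank for every prime $p$ has finite upper rank. This gives Lubotzky's gap conjecture: the subgroup growth of a finitely generated soluble group is either polynomial or of type at least $n^{\log n}$. The main tool is a chain condition. After finitely many primes are inverted, the relevant group rings of minimax groups are Noetherian modulo the modules that have no finite sections.

## 1. Introduction

The *rank* of a finite group is the least $d$ such that all its subgroups are $d$-generated. The *upper rank* $\operatorname{ur}(G)$ of a group $G$ is the supremum of the ranks of its finite quotients. The *upper $p$-rank* $\operatorname{ur}_p(G)$ is the supremum of the ranks of their Sylow $p$-subgroups. Let $s_n(G)$ be the number of subgroups of index at most $n$.

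**Theorem A.** *Let $G$ be a finitely generated soluble group. If $\operatorname{ur}_p(G)$ is finite for every prime $p$, then $\operatorname{ur}(G)$ is finite.*

**Theorem B.** *Let $G$ be a finitely generated soluble group. Either $s_n(G)$ is bounded by a polynomial in $n$, or there is $c>0$ such that $s_n(G)\ge n^{c\log n}$ for infinitely many $n$.*

### Previous results

Lubotzky, Mann and Segal [LMS] proved that a finitely generated residually finite group has polynomial subgroup growth if and only if it is virtually soluble minimax. Among all finitely generated groups there is no gap above polynomial growth [S2]. Lubotzky conjectured that there is one for soluble groups.

Theorem A is Segal's Conjecture A [S1, S3]. Segal showed that it implies Theorem B, and reduced it to a conjecture about modules over minimax groups. It was known for virtually residually nilpotent groups (Segal), and for nilpotent-by-abelian-by-polycyclic groups (Pyber and Segal [PS], building on [S1]). Osin observed that it fails without solubility. These results are surveyed in [S3], where the general case is recorded as open and an extension of the Heisenberg group over $\mathbb Z[1/2]$ is proposed as a source of counterexamples.

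Theorems A and B remove all the structural hypotheses beyond solubility. We do not claim that $n^{\log n}$ is the exact size of the gap.

### Results on modules

For a $\mathbb Z\Gamma$-module $M$, let $\operatorname{ur}_p(M)$ be the supremum of the dimensions of the finite quotient modules of $M/pM$. The next theorem contains Segal's module conjecture [S3, Conjecture B].

**Theorem C.** *Let $\Gamma$ be a residually finite soluble minimax group, and let $M$ be a submodule of a finitely generated $\mathbb Z\Gamma$-module. There is a constant $C$ such that, for every prime $p$, either $\operatorname{ur}_p(M)\le C$ or $\operatorname{ur}_p(M)=\infty$.*

Let $\pi$ be a finite set of primes. A soluble group is *$\pi$-minimax* if it has a finite subnormal series whose factors are cyclic or isomorphic to $C_{\ell^\infty}$ with $\ell\in\pi$. Call $(\Gamma,N)$ *admissible* if $N$ is a torsion-free nilpotent $\pi$-minimax normal subgroup of $\Gamma$ and $\Gamma/N$ is polycyclic. Put $k=\mathbb Z[1/\pi]$. Call a module *null* if, as a $kN$-module, it has no nonzero finite section (subquotient). Throughout, "finite" refers to cardinality.

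**Theorem D.** *Let $(\Gamma,N)$ be admissible. Every submodule $U$ of a finitely generated $k\Gamma$-module has a finitely generated submodule $U_0$ such that $U/U_0$ is null.*

For example, let $N=\{x^a:a\in\mathbb Z[1/2]\}$ and $\pi=\{2\}$. The ideals $(x^{1/2^i}-1)$ of $kN$ form a strictly ascending chain. On each factor some element of $N$ acts as $-1$. The finite quotients of $N$ have odd order, so these factors are null.

### Method

The guiding idea comes from Jacoboni and Kropholler's structure theorem for soluble groups without $\mathbb Z\wr\mathbb Z$ sections [JK, §3], which builds on [K, Proposition 4]. A minimax group need not be of type $\mathrm{FP}_\infty$, but it behaves as if it were on locally finite-dimensional coefficients. A single cohomology class is then carried by a finite-dimensional submodule, and this forces a bound on dimensions.

We use a dual form of this idea. Theorem D allows homology classes with finite coefficients, one for each prime, to be assembled into a single class. In the top degree that class is represented by a single tensor, whose length bounds all the finite upper $p$-ranks at once.

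## 2. Quoted results

Modules are right modules unless stated otherwise. In group homology we pass between left and right modules by inversion. We abbreviate "finitely generated" to f.g.

**(G1)** A f.g. residually finite group of finite upper rank is virtually soluble minimax [MS, Theorem A]. It therefore has polynomial subgroup growth [LMS].

**(G2)** A residually finite soluble minimax group has a subgroup $\Gamma$ of finite index with a torsion-free nilpotent normal subgroup $N$ such that $\Gamma/N\cong\mathbb Z^d$ for some $d$ ([LR, Chapter 5]; see also [KL, Proposition 1.3]).

For a f.g. module $V$ over a Noetherian ring $R$, put $E^aV=\operatorname{Ext}^a_R(V,R)$. The *grade* $j(V)$ is the least $a$ with $E^aV\ne0$, and $j(0)=\infty$. A nonzero module is *pure* if all its nonzero submodules have the same grade. The ring $R$ is *Auslander regular* if it has finite global dimension and, for all f.g. left or right modules $V$, every submodule of $E^aV$ has grade at least $a$. The following facts are standard; see [Bj], [Le, §§2, 4], [LvO, Chapter III] and [V, §3].

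**(R1)** Dedekind domains are Auslander regular. The property passes to matrix rings and to skew polynomial and skew Laurent extensions by automorphisms. Suppose that $z$ is a central non-zero-divisor, $R$ is $z$-adically complete, and $R/zR$ is Auslander regular. Then $R$ is Auslander regular, of global dimension at most $1+\operatorname{gl.dim}R/zR$. (Its associated graded ring is a polynomial ring over $R/zR$.)

For f.g. modules over an Auslander regular ring:

**(R2)** If $U\le V$, then $j(V)=\min\{j(U),j(V/U)\}$. Every module has a finite filtration with pure factors.

**(R3)** $V$ is zero or pure of grade $i$ if and only if $E^aE^aV=0$ for all $a\ne i$.

**(R4)** In the quotient of the category of modules of grade $\ge j$ by those of grade $>j$, every object has finite length.

## 3. Detecting finite sections

In §§3–4, $N$ is a torsion-free nilpotent $\pi$-minimax group of Hirsch length $r$. In this section $k$ may be either $\mathbb Z[1/\pi]$ or $\mathbb Z[1/\pi,\zeta]$, where $\zeta$ is a root of unity of order $\prod_{\ell\in\pi}\ell^2$. Both are Dedekind domains, unramified at every $p\notin\pi$.

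### Lattices

A subgroup $K\le N$ is *full* if each $g\in N$ has $g^m\in K$ for some $\pi$-number $m$. A *lattice* is a f.g. full subgroup that maps onto every finite quotient of $N$.

Lattices exist. Take a series of $N$ with cyclic or quasicyclic factors, and let $H$ be generated by lifts of generators of the cyclic factors. Then $H$ is full, because $\pi$-isolators in nilpotent groups are subgroups. It maps onto every finite quotient, because quasicyclic groups have no nontrivial finite quotients. Any f.g. subgroup containing a lattice is a lattice, so $N$ is the directed union of its lattices.

If $H\le H'$ are f.g. full subgroups, then $|H':H|$ is a $\pi$-number. For $p\notin\pi$ they therefore have the same pro-$p$ completion. Passing to directed unions, all full subgroups have the same pro-$p$ completion $P$. Write $\bar g$ for the image in $P$ of $g\in N$.

### Completed group algebras

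Let $p\notin\pi$, let $W$ be the ring of Witt vectors of $\overline{\mathbb F}_p$, and put
$$\Lambda=W[[P]].$$
This is a local ring with residue field $\overline{\mathbb F}_p$. The group $P$ has a central series with $r$ factors $\mathbb Z_p$. If $x_1,\dots,x_r$ are corresponding generators, the elements of $\Lambda$ are the ordered power series in the $x_i-1$. Applying (R1) repeatedly shows that $\Lambda$ is Auslander regular, of global dimension at most $r+1$.

The ring $\Lambda$ is flat on both sides over $WK$, for every full $K$. Indeed, if $K$ is f.g., then $\Lambda$ is the completion of the Noetherian ring $WK$ at the ideal generated by $p$ and the augmentation ideal. This ideal has a centralising sequence of generators, so it has the Artin–Rees property [MR, §4.2], and completion is exact on f.g. modules. The general case follows because Tor commutes with directed unions of rings.

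### Tests

A *test* for a full subgroup $K$ consists of a prime $p\notin\pi$, an embedding $k\to W$, and a representation $\rho:K\to\mathrm{GL}_e(W)$ whose image is finite of order prime to $p$. We denote it by $\rho$. It gives a ring homomorphism
$$kK\longrightarrow M_e(\Lambda),\qquad g\longmapsto\rho(g)\bar g.$$
For a $kK$-module $V$, define the right $\Lambda$-module
$$V_\rho=V\otimes_{kK}\Lambda^e\;\cong\;(V\otimes_kW^e)\otimes_{WK}\Lambda ,$$
where $(v\otimes w)g=vg\otimes\rho(g)^{-1}w$. The second description shows that $V\mapsto V_\rho$ is exact. So $M_e(\Lambda)$ is flat as a left $kK$-module, and by symmetry also as a right module. The functor commutes with direct limits and preserves finite generation.

Associativity of tensor products gives the following rules, for full subgroups $K\le K'$:
$$(\operatorname{Ind}_K^{K'}V)_\rho\cong V_{\rho|K},\qquad
(\operatorname{Res}^{K'}_KV)_\rho\cong V_{\operatorname{Ind}\rho},\qquad
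(V^\chi)_\rho\cong V_{\chi\rho}. \tag{3.1}$$
In the second rule, $K$ is normal of finite $\pi$-number index in $K'$. In the third, $\chi:K\to k^\times$ has $\pi$-number order, and $V^\chi$ is $V$ with the action $v*g=\chi(g)^{-1}vg$. If $g\in N$ normalises $K$, the conjugate module $Vg$ satisfies $(Vg)_\rho\cong V_{\rho'}$, where $\rho'(x)=\rho(g^{-1}xg)$.

Finally, let $\sigma$ be an automorphism of $W$ fixing $k$, extended coefficientwise to $\Lambda$. Applying $\sigma$ to $\Lambda^e$ gives a $\sigma$-semilinear bijection
$$V_\rho\longrightarrow V_{\sigma\rho}. \tag{3.2}$$

**Lemma 3.1.** *Let $H$ be a lattice, $U$ a f.g. $kH$-module, and $\rho$ a test for $H$. Then $j(U_\rho)\ge j(U)$. If $U$ is pure of grade $i$, then $U_\rho$ is zero or pure of grade $i$.*

*Proof.* The rings $kH$ and $M_e(\Lambda)$ are Auslander regular by (R1). By flatness on both sides, the functors $E^a$ commute with extension of scalars from the first to the second. Now use (R3) and the Morita equivalence between $M_e(\Lambda)$ and $\Lambda$. ∎

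**Lemma 3.2.** *A $kN$-module $V$ is null if and only if $V_\rho=0$ for all tests $\rho$. Hence null modules are closed under submodules, quotients, extensions and sums.*

*Proof.* Let $X$ be a finite simple section of $V$. It is killed by a maximal ideal $\mathfrak p$ of $k$, of residue characteristic $p\notin\pi$. Choose $k\to W$ sending $\mathfrak p$ into $pW$. The image of $N$ in $\operatorname{Aut}X$ is nilpotent, so its Sylow $p$-subgroup is normal and therefore trivial. Thus the dual of the $\overline{\mathbb F}_p$-representation $X\otimes_kW$ lifts to a test $\rho$. Evaluation gives a nonzero map $X_\rho\to\overline{\mathbb F}_p$. By exactness, $V_\rho\ne0$.

Conversely, if $V_\rho\neq0$, then $U_\rho\ne0$ for some f.g. $U\le V$. By Nakayama's lemma, $U\otimes_{kN}\overline{\mathbb F}_p^{\,e}\ne0$. So $U$ has a nonzero homomorphism to the dual of $\overline{\mathbb F}_p^{\,e}$. There $kN$ acts through a finite ring, so the image of $U$ is finite. ∎

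**Lemma 3.3.** *Let $(\Gamma,N)$ be admissible, let $k=\mathbb Z[1/\pi]$, and let $\kappa$ be $k$ or $\mathbb F_p$ with $p\notin\pi$. If $V$ is a null $\kappa\Gamma$-module and $X$ is a finite left $\kappa\Gamma$-module, then $\operatorname{Tor}^{\kappa\Gamma}_*(V,X)=0$.*

*Proof.* There is a spectral sequence $H_a(\Gamma/N,\operatorname{Tor}^{\kappa N}_b(V,X))\Rightarrow\operatorname{Tor}_{a+b}^{\kappa\Gamma}(V,X)$, so we may assume $\Gamma=N$. We may then assume that $X$ is simple.

Lift $X\otimes_kW$ to a test $\rho$. Then $X\otimes_kW$ is a left module over $R=\kappa\otimes_kM_e(\Lambda)$. The ring $R$ is flat over $\kappa N$, and $V\otimes_{\kappa N}R=0$ by Lemma 3.2. Hence $\operatorname{Tor}^{\kappa N}_*(V,X\otimes_kW)=0$. As a $\kappa N$-module, $X\otimes_kW$ is a nonzero direct sum of copies of $X$. ∎

## 4. The chain condition for nilpotent groups

Take $k=\mathbb Z[1/\pi,\zeta]$ in this section.

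The ring $kN$ is the directed union of the Noetherian rings $kH$, with $H$ a lattice, and is free over each of them. So every finitely presented $kN$-module is induced from a lattice, and its f.g. submodules are finitely presented. The finitely presented modules therefore form an abelian category. The same applies to every full subgroup of $N$.

Call a module *basic of grade $i$* if it has the form $\operatorname{Ind}_H^NU$, where $H$ is a lattice and $U$ is pure of grade $i$ over $kH$. By (R2), (3.1) and Lemma 3.1:

**(F)** Every finitely presented $kN$-module has a finite filtration with basic factors. If $B$ is basic of grade $i$, then every $B_\rho$ is zero or pure of grade $i$.

For a full subgroup $K$, let $\mathcal C_j(K)$ be the category of finitely presented $kK$-modules $V$ with $j(V_\rho)\ge j$ for all tests $\rho$ of $K$. This is a Serre subcategory. Fix $j$, and put
$$\mathcal A(K)=\mathcal C_j(K)/\mathcal C_{j+1}(K).$$
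For $V\in\mathcal C_j(K)$, let $\mu(V,\rho)$ be the length of $V_\rho$ in the quotient category of (R4). It is a nonnegative integer, additive in $V$ and in $\rho$. It depends only on the isomorphism class of $V$ in $\mathcal A(K)$. The object $V$ is zero in $\mathcal A(K)$ exactly when $\mu(V,\rho)=0$ for all $\rho$.

**Proposition 4.1.** *Every object of $\mathcal A(N)$ has finite length.*

*Proof.* We use induction on the number of quasicyclic factors in a series for $N$.

If there are none, then $N$ is f.g., and by (R2) it suffices to treat a pure module in $\mathcal C_j(N)$. If its grade is not $j$, it is zero in $\mathcal A(N)$ by Lemma 3.1. If its grade is $j$, apply (R4) to $kN$, noting that modules of grade $>j$ lie in $\mathcal C_{j+1}(N)$.

Otherwise $N/[N,N]$ is not f.g., so it has a quotient $C_{\ell^\infty}$ with $\ell\in\pi$. We obtain full normal subgroups
$$N_0<N_1<\cdots,\qquad N=\bigcup_bN_b,\qquad N_b/N_0\cong C_{\ell^b}.$$
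By induction, all objects of $\mathcal A_b:=\mathcal A(N_b)$ have finite length. Square brackets will denote classes in the Grothendieck group of $\mathcal A_b$, which is free on the simple objects. By the rules in §3, induction, restriction between the $N_b$, conjugation and twisting give exact functors on these quotient categories.

For $V\in\mathcal A_b$, let $\lambda(V)\le\infty$ be the length of $\operatorname{Ind}^NV$ in $\mathcal A(N)$. This function is additive, and is unchanged by inducing to a larger $N_c$. Call $V$ *visible* if $\lambda(V)>0$. Any finite chain of f.g. submodules of $\operatorname{Ind}^NV$ is induced from some $N_c$. Hence
$$\lambda(V)\le\sup_{c\ge b}\ \#\{\text{visible composition factors of }\operatorname{Ind}^{N_c}V\}, \tag{4.1}$$
where factors are counted with multiplicity.

By (F), we need only treat basic modules of grade $j$. Each is induced from an object of some $\mathcal C_j(N_a)$. So it suffices to prove $\lambda(S)<\infty$ for every $a$ and every simple $S\in\mathcal A_a$.

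For $b\ge1$, call a simple $T\in\mathcal A_b$ *stable* if $T^\chi\cong T$ for all $\ell$ characters $\chi$ of $N_b/N_{b-1}$. If $T$ is not stable, these twists are pairwise non-isomorphic, since $\ell$ is prime.

*Step 1. Let $S\in\mathcal A_b$ be simple, and let $T$ be a composition factor of $\operatorname{Ind}S\in\mathcal A_{b+1}$. Every composition factor of $\operatorname{Ind}S$ is a twist of $T$ by a character of $N_{b+1}/N_b$. If $T$ is not stable, then*
$$\operatorname{Res}T\cong S,\qquad[\operatorname{Ind}S]=\sum_\chi[T^\chi]. \tag{4.2}$$

The object $\operatorname{Res}\operatorname{Ind}S$ is a direct sum of $N_{b+1}$-conjugates of $S$. So all composition factors of $\operatorname{Res}T$ are such conjugates; let $m$ be their number. The ring $k$ contains $1/\ell$ and the $\ell$-th roots of unity, so $\operatorname{Ind}\operatorname{Res}T\cong\bigoplus_\chi T^\chi$. Therefore
$$m[\operatorname{Ind}S]=\sum_\chi[T^\chi].$$
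This proves the first assertion. If the twists are distinct, then $m=1$. Since $\operatorname{Res}T$ is isomorphic to its $N_{b+1}$-conjugates, (4.2) follows.

*Step 2. If $T\in\mathcal A_b$ is stable, then $\lambda(T)<\infty$.*

Let $\psi$ be a faithful character of the cyclic group $N_{b+1}/N_{b-1}$ of order $\ell^2$. Its values lie in $k$. Let $T'$ be a composition factor of $\operatorname{Ind}T\in\mathcal A_{b+1}$. Stability gives $(\operatorname{Ind}T)^\psi\cong\operatorname{Ind}T$, so $(T')^\psi$ is also a composition factor. By Step 1, $(T')^\psi\cong(T')^{\psi^{\ell i}}$ for some $i$. The character $\psi^{1-\ell i}$ generates $\langle\psi\rangle$, so $T'$ is stable. By Step 1 again, it is the only composition factor up to isomorphism.

Iterating, for each $c\ge b$ we have $[\operatorname{Ind}^{N_c}T]=m_c[T_c]$ with $T_c$ simple. We may assume that $T$ is visible. Choose a test $\rho$ of $N$ with $\mu(\operatorname{Ind}^NT,\rho)>0$. This integer equals $m_c\,\mu(\operatorname{Ind}^NT_c,\rho)$, so the $m_c$ are bounded. Now apply (4.1).

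*Step 3. No simple $S\in\mathcal A_a$ has $\lambda(S)=\infty$.*

Suppose otherwise, and put $S_a=S$. By additivity, we can successively choose a composition factor $S_{b+1}$ of $\operatorname{Ind}S_b$ with $\lambda(S_{b+1})=\infty$. By Step 2 none of these factors is stable. Hence
$$\operatorname{Res}S_{b+1}\cong S_b,\qquad[\operatorname{Ind}S_b]=\sum_\chi[S_{b+1}^\chi]\qquad(b\ge a). \tag{4.3}$$

We claim that $S_{b+1}^\chi$ is not visible when $\chi\ne1$. Let $\rho$ be a test of $N$, and use the same letter for its restrictions. For any $c>b$, (3.1) and (4.3) give
$$\mu(\operatorname{Ind}^NS_{b+1}^\chi,\rho)
=\mu(S_{b+1},\chi\rho)
=\mu\bigl(S_c,\operatorname{Ind}_{N_{b+1}}^{N_c}(\chi\rho)\bigr)
=\sum_\psi\mu(S_c,\psi\rho). \tag{4.4}$$
Here $\psi$ runs over the characters $N_c/N_b\to W^\times$ extending $\chi$. Since $\chi\neq1$, each has order exactly $\ell^{c-b}$.

Choose a positive power $\sigma$ of the Frobenius automorphism of $W$ that fixes $k$ and the character values of $\rho$. It acts on roots of unity of order prime to $p$ by $\xi\mapsto\xi^q$, where $q>1$ is a power of $p$ independent of $c$. Since the image of $\rho$ has order prime to $p$, we have $\sigma\rho\cong\rho$.

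The automorphism $\sigma$ permutes the characters in (4.4) by $\psi\mapsto\psi^q$. By (3.2), the summands are constant on its orbits. Every orbit has length equal to the multiplicative order of $q$ modulo $\ell^{c-b}$. This order therefore divides the left side of (4.4). It tends to infinity with $c$, while the left side does not depend on $c$. So the left side is zero, which proves the claim.

Inducing an object that is not visible produces no visible composition factors. By (4.3) and the claim, $\operatorname{Ind}^{N_c}S$ has at most one visible composition factor for each $c$. Then (4.1) gives $\lambda(S)\le1$, a contradiction. ∎

Let $A$ be a ring with a homomorphism $kN\to A$. An $A$-module $U$ is *almost f.g.* if $U/U_0$ is null for some f.g. $A$-submodule $U_0$. A module is *almost Noetherian* if all its submodules are almost f.g. Equivalently, in every ascending sequence of submodules, all but finitely many factors are null.

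By Lemma 3.2, both properties are closed under extensions, and the second is closed under sections. We call $A$ almost Noetherian if it is so as a right module. In that case so is every f.g. $A$-module.

**Proposition 4.2.** *The rings $kN$ and $\mathbb Z[1/\pi]N$ are almost Noetherian.*

*Proof.* We show by downward induction on $j$ that every $V\in\mathcal C_j(N)$ is almost Noetherian. If $j>r+1$, all $V_\rho$ vanish and $V$ is null.

Let $U\le V\in\mathcal C_j(N)$. By Proposition 4.1, some f.g. submodule of $U$ has maximal length in $\mathcal A(N)$. Factoring it out, we may assume that all f.g. submodules of $U$ lie in $\mathcal C_{j+1}(N)$.

Filter $V$ as in (F). Each factor $U_B$ of the induced filtration of $U$ embeds in a basic factor $B$, and its f.g. submodules lie in $\mathcal C_{j+1}(N)$. If $B\in\mathcal C_{j+1}(N)$, then $U_B$ is almost f.g. by induction. Otherwise $B$ is basic of grade $j$. For f.g. $U'\le U_B$, the module $U'_\rho$ then has grade $>j$ and lies in $B_\rho$, which is zero or pure of grade $j$. So $U'_\rho=0$, and $U_B$ is null. Thus $U$ is almost f.g.

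Taking $j=0$ proves the assertion for $kN$. Now tensor an ascending sequence of right ideals of $\mathbb Z[1/\pi]N$ with $k$, which is free of finite rank over $\mathbb Z[1/\pi]$. Nonzero finite sections remain nonzero and finite, so the second assertion follows. ∎

## 5. Polycyclic extensions and homology

From now on $k=\mathbb Z[1/\pi]$, and $(\Gamma,N)$ is admissible. The first lemma adapts Hall's version of the Hilbert basis theorem [H].

**Lemma 5.1.** *Let $A$ be almost Noetherian. Then so is $A[t]$. So is any ring $B\supseteq A$ with a homomorphism $k\Gamma\to B$ extending $kN\to A$, provided that $\Gamma$ normalises $A$ and $B$ is generated by $A$ and the image of $\Gamma$.*

*Proof.* For a right ideal $I$ of $A$, let $I^+/I$ be the largest null submodule of $A/I$. The operation $I\mapsto I^+$ preserves inclusions, and the ideals $I^+$ satisfy the ascending chain condition.

Let $\tau$ be a $k$-linear automorphism of $A$ that is compatible with an automorphism of $N$. Twisting by $\tau$ preserves nullity. Let $J_1\le J_2\le\cdots$ be right ideals of $A[t;\tau]$. Let $J_n(i)$ be the right ideal of $A$ consisting of the coefficients of $t^i$ in elements of $J_n$ of degree at most $i$.

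The ideals $J_n(i)^+$ increase with both $n$ and $i$. So they are constant once both indices are large, and they stabilise in $n$ for each of the finitely many remaining $i$. Thus, for large $n$, the module $J_{n+1}(i)/J_n(i)$ is null for every $i$. Twists of these modules are the factors of the degree filtration on $J_{n+1}/J_n$, so that module is null.

Hence $A[t;\tau]$ is almost Noetherian. So is $A[t^{\pm1};\tau]$, since each of its right ideals $J$ equals $\bigcup_i(J\cap A[t;\tau])t^{-i}$. Finally, a subnormal series of $\Gamma/N$ with cyclic factors builds $B$ from $A$ by taking quotients of such skew Laurent rings. ∎

Proposition 4.2 and Lemma 5.1, with $A=kN$ and $B=k\Gamma$, prove **Theorem D**.

For polycyclic groups the next result is due to Jategaonkar [J] and Roseblade [R]. We adapt the Rees ring argument.

**Proposition 5.2.** *Let $p\notin\pi$. A f.g. $\mathbb F_p\Gamma$-module $M$ with a finite essential submodule $U$ is finite.*

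*Proof.* Use induction on the Hirsch length of $\Gamma$. We may assume that $\Gamma$ is infinite. We may also assume $N\ne1$, since an infinite polycyclic group has a nontrivial free abelian normal subgroup. Replacing $N$ by $C_N(U)$, we may assume that $N$ acts trivially on $U$. Nullity will refer to this $N$.

Let $Z$ be the centre of $N$, and let $\mathfrak z$ be the augmentation ideal of $\mathbb F_pZ$. Choose a lattice $\langle z_1,\dots,z_s\rangle$ of $Z$, and let $\mathfrak z_0$ be the ideal of $\mathbb F_pZ$ generated by the $z_a-1$. With a central variable $t$, form the rings
$$A_0=\bigoplus_{i\ge0}\mathfrak z_0^i\,\mathbb F_pN\,t^i\ \subseteq\ A=\bigoplus_{i\ge0}\mathfrak z^i\,\mathbb F_pN\,t^i\ \subseteq\ B=\bigoplus_{i\ge0}\mathfrak z^i\,\mathbb F_p\Gamma\,t^i .$$
The ring $A_0$ is a quotient of a polynomial ring in $s$ variables over $kN$, so it is almost Noetherian.

We claim that $Y_i=\mathfrak z^i\mathbb F_pN/\mathfrak z_0^i\mathbb F_pN$ is null. It is killed by $\mathfrak z_0^i$. A finite simple section would therefore be killed by $\mathfrak z_0$, and so by $\mathfrak z$, because a lattice maps onto each finite quotient of $Z$. On the other hand, each $z\in Z$ satisfies
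$$(z-1)(1+z+\dots+z^{m-1})\in\mathfrak z_0$$
for some $\pi$-number $m$. So every element of $Y_i$ is killed by an element of $\mathbb F_pZ$ with nonzero augmentation. No nonzero section can then be killed by $\mathfrak z$. This proves the claim.

Thus $A/A_0$ is null. So $A$ is almost Noetherian as an $A_0$-module, and hence as a ring. By Lemma 5.1, $B$ is almost Noetherian.

The $B$-module $\bigoplus_iM\mathfrak z^it^i$ is f.g. Since $U\mathfrak z=0$, the sums $\bigoplus_{i\le n}(U\cap M\mathfrak z^i)t^i$ form an ascending sequence of submodules. Its factors are finite and eventually null, so they are eventually zero. As $U$ is essential, $M\mathfrak z^n=0$ for some $n$.

Let $M_i$ be the submodule of $M$ annihilated by $\mathfrak z^i$. The pair $(\Gamma/Z,N/Z)$ is admissible and has smaller Hirsch length. By induction, every f.g. submodule of $M_1$ is finite. By Theorem D, $M_1$ has a finite submodule with null quotient. That quotient is a union of finite modules, so it is zero. Hence $M_1$ is finite.

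For $i\geq1$, the map $m\mapsto(z\mapsto m(z-1))$ embeds $M_{i+1}/M_i$ in $\operatorname{Hom}(Z/Z^p,M_i/M_{i-1})$. Since $Z/Z^p$ is finite, every $M_i$ is finite. In particular $M=M_n$ is finite. ∎

**Proposition 5.3.**

(a) *Let $M$ be a submodule of a f.g. $k\Gamma$-module, and let $(X_\alpha)$ be any family of finite left $k\Gamma$-modules. For every $i$, the natural map*
$$\operatorname{Tor}_i^{k\Gamma}\Bigl(M,\prod_\alpha X_\alpha\Bigr)\longrightarrow\prod_\alpha\operatorname{Tor}_i^{k\Gamma}(M,X_\alpha)$$
*is surjective.*

(b) *Let $p\notin\pi$, and let $M$ be a submodule of a f.g. $\mathbb F_p\Gamma$-module. If $M$ has no nonzero finite quotient, then $H_*(\Gamma,M\otimes_{\mathbb F_p}X)=0$ for every finite $\mathbb F_p\Gamma$-module $X$.*

*Proof.* Let $\kappa$ be $k$ in (a) and $\mathbb F_p$ in (b). Applying Theorem D to $M$ and then to successive kernels gives a complex
$$\cdots\to L_1\to L_0\to M\to0$$
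with null homology, in which the $L_i$ are f.g. free $\kappa\Gamma$-modules. Lift the augmentation to a chain map from $L$ to a projective resolution of $M$. This gives maps, natural in $Y$,
$$H_i(L\otimes_{\kappa\Gamma}Y)\longrightarrow\operatorname{Tor}_i^{\kappa\Gamma}(M,Y). \tag{5.1}$$
The cone of the chain map is a bounded-below complex of projectives with null homology. By Lemma 3.3 and the hyperhomology spectral sequence, its tensor product with any finite module is exact. So (5.1) is an isomorphism for finite $Y$.

(a) The left side of (5.1) commutes with products, since the $L_i$ are f.g. free. Thus (5.1) for $Y=\prod X_\alpha$, followed by the map in (a), is an isomorphism.

(b) Write $\widehat V$ for the inverse limit of the finite quotients of $V$. We claim that this functor is exact on sections of f.g. $\mathbb F_p\Gamma$-modules.

Let $V$ be f.g., and let $U_0\le U\le V$ with $U/U_0$ finite. Choose $V_0\le V$ maximal subject to $V_0\cap U=U_0$. Then $V/V_0$ is an essential extension of $U/U_0$, so it is finite by Proposition 5.2. Hence the profinite topology of $V$ induces that of each submodule. Inverse limits of finite modules are exact, so the claim follows.

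Both $M$ and all null modules have zero completion. Hence $\widehat L$ is exact. It is a bounded-below complex of free modules over $\Omega=\mathbb F_p[[\widehat\Gamma]]$, so it is contractible. For finite $X$, the complex $L\otimes_{\mathbb F_p\Gamma}X=\widehat L\otimes_\Omega X$ is therefore exact. By (5.1),
$$H_*(\Gamma,M\otimes X)=\operatorname{Tor}^{\mathbb F_p\Gamma}_*(M,X)=0.\qquad∎$$

## 6. Proof of Theorem C

### Reductions

Passing to a subgroup of finite index in $\Gamma$ does not change $\operatorname{ur}_p(M)$. Indeed, a finite-index submodule for the subgroup has only finitely many $\Gamma$-translates, and we can intersect them. By (G2), we may assume that $(\Gamma,N)$ is admissible for some $\pi$, with $\Gamma/N\cong\mathbb Z^d$.

We may disregard finitely many primes, so we replace $M$ by $M\otimes k$. By Theorem D, its $\mathbb Z$-torsion submodule $T$ has a f.g. submodule $T_0$ with $T/T_0$ null. The module $T_0$ has finite exponent. If $p$ does not divide that exponent, then $T$ maps to zero in every finite quotient of $M/pM$. So we may factor out $T$, and assume that $M$ is flat over $k$. Then, naturally in $Y$,
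$$\operatorname{Tor}^{k\Gamma}_*(M,Y)=H_*(\Gamma,M\otimes_kY).$$

### Top homology

Let $r$ be the Hirsch length of $N$, and put $h=r+d$. A lattice $H$ of $N$ is an orientable Poincaré duality group of dimension $r$ [Br, VIII.10]. For every $\Gamma$-module $Y$, this gives a natural map
$$\eta_H:\ Y^H\cong H_r(H,Y)\longrightarrow H_r(N,Y).$$
Since $N$ is the directed union of its lattices, $H_i(N,Y)=0$ for $i>r$. Moreover:

**(i)** Every element of $H_r(N,Y)$ lies in the image of some $\eta_H$.

**(ii)** If $Y$ is a finite $\mathbb F_p\Gamma$-module and $p\notin\pi$, then every $\eta_H$ is an isomorphism.

For (ii), let $H\le H'$ be lattices. Under duality, the map $H_r(H,Y)\to H_r(H',Y)$ is, up to sign, the norm map $Y^H\to Y^{H'}$. Both spaces equal $Y^N$, because lattices map onto finite quotients of $N$. So the norm is multiplication by the $\pi$-number $|H':H|$, which is invertible.

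The Lyndon–Hochschild–Serre spectral sequence and duality for $\mathbb Z^d$ give a natural injection
$$\theta:\ H_h(\Gamma,Y)\cong H_d(\Gamma/N,H_r(N,Y))\cong H_r(N,Y)^{\Gamma/N}\subseteq H_r(N,Y).$$

For $p\notin\pi$, the $\Gamma/N$-module $H_r(N,\mathbb F_p)$ is one-dimensional by (ii). Let $\varepsilon_p$ be its dual. Then $\Gamma$ acts trivially on $H_r(N,\varepsilon_p)=H_r(N,\mathbb F_p)\otimes\varepsilon_p$. So we can choose
$$0\ne c_p\in H_h(\Gamma,\varepsilon_p).$$

### One class for each prime

Let $\Sigma$ be the set of primes $p\notin\pi$ with $\operatorname{ur}_p(M)<\infty$. For $p\in\Sigma$, choose an exact sequence
$$0\to K_p\to M/pM\to E_p\to0,\qquad\dim E_p=\operatorname{ur}_p(M).$$
By maximality of this dimension, $K_p$ has no nonzero finite quotient. Put $X_p=E_p^*\otimes\varepsilon_p$. By Proposition 5.3(b), the map
$$H_h(\Gamma,M\otimes_kX_p)\longrightarrow H_h(\Gamma,E_p\otimes X_p) \tag{6.1}$$
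is an isomorphism.

For dual bases $(e_i)$ and $(e_i^*)$ of $E_p$ and $E_p^*$, define the $\Gamma$-homomorphism
$$\delta_p:\varepsilon_p\to E_p\otimes X_p,\qquad a\mapsto\sum_ie_i\otimes(e_i^*\otimes a).$$
If $a\neq0$, then $\delta_p(a)$ has tensor rank $\dim E_p$: it is not a sum of fewer elementary tensors.

### One class for all primes

Put $X=\prod_{p\in\Sigma}X_p$, and let $f_p:M\otimes_kX\to E_p\otimes X_p$ be the natural map. By (6.1) and Proposition 5.3(a), there is a single class $u\in H_h(\Gamma,M\otimes_kX)$ with
$$(f_p)_*u=(\delta_p)_*c_p\qquad\text{for all }p\in\Sigma.$$
By (i), $\theta(u)=\eta_H(w)$ for some lattice $H$ and some $w\in(M\otimes_kX)^H$. Write $w$ as a finite sum
$$w=\sum_{i=1}^Cm_i\otimes x_i .$$

Fix $p\in\Sigma$. By (ii), $\theta(c_p)=\eta_H(a_p)$ for some nonzero $a_p\in\varepsilon_p$. Naturality gives
$$\eta_H(f_p(w))=\theta((f_p)_*u)=\theta((\delta_p)_*c_p)=\eta_H(\delta_p(a_p)).$$
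Applying (ii) to the finite module $E_p\otimes X_p$, we obtain $f_p(w)=\delta_p(a_p)$. The left side has tensor rank at most $C$, and the right side has tensor rank $\dim E_p$. So $\operatorname{ur}_p(M)\le C$ for all $p\in\Sigma$. ∎

## 7. Proofs of Theorems A and B

The reduction to modules is due to Segal [S1, S3]. We include a direct argument for both theorems.

Let $G$ be a f.g. soluble group. If $\operatorname{ur}(G)$ is finite, then $G$ has polynomial subgroup growth, by (G1) applied to its largest residually finite quotient. So assume $\operatorname{ur}(G)=\infty$. We must find a prime $p$ with $\operatorname{ur}_p(G)=\infty$, and prove the lower bound in Theorem B.

### A module of infinite upper $p$-rank

Let $D_i$ be the closure of the $i$-th derived subgroup in the profinite topology of $G$. For large $i$, the groups $G/D_i$ and $G$ have the same finite quotients. Choose $i$ such that $\operatorname{ur}(G/D_i)$ is finite and $\operatorname{ur}(G/D_{i+1})$ is infinite. Put $A=D_i$. Since $[A,A]\le D_{i+1}$, the group $G/[A,A]$ has infinite upper rank.

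The group $G/A$ is residually finite. By (G1) and (G2), there is a subgroup $G_0\ge A$ of finite index in $G$ such that $\Gamma=G_0/A$ has the form described in (G2). In particular, $\Gamma$ has a subnormal series with $h$ factors, each a subgroup of $\mathbb Q$. Every finite image of $\Gamma$ therefore has a subnormal series with $h$ cyclic factors, and has rank at most $h$.

Put $M=A/[A,A]$, and let $I(\cdot)$ denote the integral augmentation ideal. The standard embedding $a\mapsto a-1$ places $M$ in the f.g. $\mathbb Z\Gamma$-module $I(G_0)/I(G_0)I(A)$. So Theorem C applies.

If every $\operatorname{ur}_p(M)$ were finite, they would have a common bound $C$. Every finite quotient of $G_0/[A,A]$ would then have rank at most $C+h$, and $G/[A,A]$ would have finite upper rank. Hence $\operatorname{ur}_p(M)=\infty$ for some prime $p$, which we now fix.

### Large elementary abelian sections

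For arbitrarily large $m$, there is a quotient module $E$ of $M/pM$ of dimension $m$. Put $G_1=C_{G_0}(E)$ and $\Gamma_1=G_1/A$. Elements of $\mathrm{GL}_m(\mathbb F_p)$ have order less than $p^m$, so
$$|G_0:G_1|\le p^{hm}.$$

A subgroup $Q$ of $\mathbb Q$ is a directed union of torsion-free cyclic groups. For a finite $\mathbb F_pQ$-module $Y$, the groups $H_0(Q,Y)$ and $H_1(Q,Y)$ thus have dimension at most $\dim Y$, and the higher homology vanishes. Applying the Lyndon–Hochschild–Serre spectral sequence along the induced series of $\Gamma_1$ gives $\sum_i\dim H_i(\Gamma_1,\mathbb F_p)\le2^h$.

In the exact sequence
$$H_2(\Gamma_1,\mathbb F_p)\to(M/pM)_{\Gamma_1}\to H_1(G_1,\mathbb F_p),$$
the middle term maps onto $E$. So, for $m>2^h$, the group $G_1$ maps onto an elementary abelian $p$-group of rank $m'=m-2^h$.

This elementary abelian group is a section of a finite quotient of $G$. Since $m$ is unbounded, $\operatorname{ur}_p(G)=\infty$. This proves **Theorem A**.

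The same group has at least $p^{\lfloor m'^2/4\rfloor}$ subgroups. Their preimages have index at most $n=|G:G_0|\,p^{(h+1)m}$ in $G$. Therefore
$$\log s_n(G)\ge\Bigl\lfloor\frac{(m-2^h)^2}{4}\Bigr\rfloor\log p\ge c(\log n)^2$$
for a constant $c>0$ and all sufficiently large such $m$. This proves **Theorem B**. ∎

## References

[Bj] J.-E. Björk, The Auslander condition on Noetherian rings, in *Séminaire d'Algèbre P. Dubreil et M.-P. Malliavin*, Lecture Notes in Math. 1404, Springer, 1989, 137–173.

[Br] K. S. Brown, *Cohomology of Groups*, Springer, 1982.

[H] P. Hall, Finiteness conditions for soluble groups, *Proc. London Math. Soc.* (3) 4 (1954), 419–436.

[JK] L. Jacoboni and P. Kropholler, Soluble groups with no $\mathbb Z\wr\mathbb Z$ sections, *Ann. H. Lebesgue* 3 (2020), 981–998; arXiv:1805.11497.

[J] A. V. Jategaonkar, Integral group rings of polycyclic-by-finite groups, *J. Pure Appl. Algebra* 4 (1974), 337–343.

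[K] P. H. Kropholler, On finitely generated soluble groups with no large wreath product sections, *Proc. London Math. Soc.* (3) 49 (1984), 155–169.

[KL] P. Kropholler and K. Lorensen, Virtually torsion-free covers of minimax groups, arXiv:1510.07583.

[LR] J. C. Lennox and D. J. S. Robinson, *The Theory of Infinite Soluble Groups*, Oxford University Press, 2004.

[Le] T. Levasseur, Some properties of non-commutative regular graded rings, *Glasgow Math. J.* 34 (1992), 277–300.

[LvO] H. Li and F. van Oystaeyen, *Zariskian Filtrations*, Kluwer, 1996.

[LMS] A. Lubotzky, A. Mann and D. Segal, Finitely generated groups of polynomial subgroup growth, *Israel J. Math.* 82 (1993), 363–371.

[MS] A. Mann and D. Segal, Uniform finiteness conditions in residually finite groups, *Proc. London Math. Soc.* (3) 61 (1990), 529–545.

[MR] J. C. McConnell and J. C. Robson, *Noncommutative Noetherian Rings*, revised edition, Amer. Math. Soc., 2001.

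[PS] L. Pyber and D. Segal, Finitely generated groups with polynomial index growth, *J. reine angew. Math.* 612 (2007), 173–211; arXiv:0711.0687.

[R] J. E. Roseblade, Applications of the Artin–Rees lemma to group rings, *Symposia Math.* 17 (1976), 471–478.

[S1] D. Segal, On modules of finite upper rank, *Trans. Amer. Math. Soc.* 353 (2001), 391–410.

[S2] D. Segal, The finite images of finitely generated groups, *Proc. London Math. Soc.* (3) 82 (2001), 597–613.

[S3] D. Segal, On groups of finite upper rank, arXiv:2104.12281 (2021).

[V] O. Venjakob, On the structure theory of the Iwasawa algebra of a $p$-adic Lie group, *J. Eur. Math. Soc.* 4 (2002), 271–311; arXiv:math/0106269.
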